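# The rate of Muller's ratchet and the speed of fitness waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider Haigh's model of Muller's ratchet with population size $N$, selection coefficient $s$ and mutation rate $\lambda$, where $\theta=\lambda/s$ is large. We prove that the long-run click rate has a phase transition at $\log (Ns)=\theta$. Below it, the rate is asymptotic to the value predicted by Rouzine, Wakeley and Coffin. Above it, the ratchet is exponentially slow, and we find the exponent. The same method gives the speed of adaptation of Wright–Fisher populations, with the exact constant, in three regimes.

## 1. Introduction

### 1.1 The problem and earlier results

In Haigh's model [Hai] there are $N$ individuals, and one carrying $k$ mutations has fitness $(1-s)^k$. Each member of the next generation independently picks a parent with probability proportional to fitness, and acquires a Poisson($\lambda$) number of further mutations. If $k_t^*$ is the least number of mutations present in generation $t$, the *click rate* is
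$$R=\lim_{t\to\infty}k_t^*/t .$$
Determining $R$ is a long-standing open problem; see [EPW] and the recent accounts in [ISW, HPW]. Put $\theta=\lambda/s$.

*Predictions.* Rouzine, Wakeley and Coffin [RWC] derived a formula for the fast ratchet by a nonrigorous travelling-wave argument; see also [RBW, eq. (22)]. Etheridge, Pfaffelhuber and Wakolbinger [EPW] proposed a rule of thumb in terms of $\gamma=\theta/\log(N\lambda)$. It says that $R$ has order $N^{\gamma-1}\lambda^\gamma$ for $1/2<\gamma<1$, and is exponentially small in $(N\lambda)^{1-\gamma}$ for $\gamma<1/2$. They cautioned that the transition moves to larger $\gamma$ when $N\lambda$ is very large. Heuristics in [NS, HPW] point to $Nse^{-\theta}$ as the parameter governing the slow ratchet.

*Theorems.* For the diffusion version of the model, the ratchet clicks in finite time [AP], and quasi-stationarity between clicks is analysed in [MPV]. Heinzel, Pfaffelhuber and Wakolbinger [HPW] expand the mean load to first order in the noise, for fixed $\theta$ and a fixed time horizon. The click rate is known for the *tournament* ratchet [GSW, ISW], a different model in which the best class evolves autonomously. To my knowledge, no asymptotics of $R$ have been proved for the classical ratchet with large $\theta$.

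### 1.2 Results

**Theorem 1.** Suppose that $s\to0$, $\theta\to\infty$, $Ns\ge1$ and $\theta^{-1}\log(Ns)\to a\in[0,\infty]$.

(i) We have $R/\lambda\to v_*(a)$. Here $v_*(a)=0$ for $a\ge1$, and for $a<1$ it is the unique $v\in(0,1]$ with
$$a=1-\frac v2\Big[\log^2\frac ev+1\Big].$$

(ii) If moreover $1<a<\infty$, $\lambda\to0$ and $\log\log N=o(\theta)$, then
$$\log\frac1R=(Ns)^{1-1/a+o(1)}=(N\lambda)^{1-\gamma+o(1)} .$$

Part (i) is the Rouzine–Wakeley–Coffin formula to leading order. In (ii) we have $\gamma\to1/a$, and the hypotheses hold, for example, when $\lambda=N^{-\beta}$ with fixed $\beta,\gamma\in(0,1)$. So the exponential part of the rule of thumb holds for every $\gamma\in(0,1)$, and its power law is false as an asymptotic statement.

We work in a more general model. Each individual has a log-fitness $x\in\mathbb R$. Each child picks a parent with probability proportional to $e^x$, and adds an independent copy of a random variable $\xi$ to the parent's value. We assume that $\psi(y)=\log\mathbb Ee^{y\xi}$ is finite on $\mathbb R$. The population has a deterministic long-run speed $V$ (Lemma 3). For the ratchet, $\xi=-\sigma J$ with $J\sim\mathrm{Poisson}(\lambda)$ and $\sigma=-\log(1-s)$, so $V=-\sigma R$. Define
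$$G(v)=\int_0^\infty y\,\big(v-\psi'(y)\big)^+\,dy .$$

**Theorem 2.** For every $N$ and every such $\xi$, we have $G(V)\le\log N$. As $N\to\infty$, this bound is sharp in the following cases.

(a) If $\xi$ is a fixed centred Gaussian of variance $\nu>0$, then $V\sim(6\nu^2\log N)^{1/3}$.

(b) Let $\xi=\sigma(J-J')$, where $J,J'$ are independent Poisson variables with means $\lambda$ and $\lambda'=O(\lambda)$, and $0<\sigma=O(1)$. Suppose that $u=\log(\sigma\lambda^{-1}\log N)\to\infty$ and $u+|\log\sigma|=o(\log N)$. Then $V\sim2\sigma^2u^{-2}\log N$. In particular, for fixed $\sigma,\lambda,\lambda'$,
$$V\sim\frac{2\sigma^2\log N}{(\log\log N)^2}.$$

(c) Let $\xi=\sigma(Z_1+\dots+Z_J)$, where $J\sim\mathrm{Poisson}(\lambda)$ and the $Z_i$ are independent copies of a fixed bounded variable $Z\not\equiv0$. Suppose that $\sigma\to0$, $|\log\sigma|=o(\log N)$ and $\sigma\lambda^{-1}\log N\to a\in(0,\infty)$. Then $V/(\lambda\sigma)\to\sup\{v:g(v)\le a\}$, where
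$$g(v)=\int_0^\infty y\,\big(v-H'(y)\big)^+dy,\qquad H(y)=\mathbb Ee^{yZ}-1 .$$

The travelling-wave theory behind (a) goes back to Tsimring, Levine and Kessler [TLK]. It has been studied rigorously in a branching model without fixed population size [RS].

Earlier results related to (b) concern Moran models. For fixed parameters, Yu, Etheridge and Cuthbertson [YEC] proved a lower bound $(\log N)^{1-\delta}$. Kelly [K1, K2] obtained bounds of order $\log N/(\log\log N)^2$ without matching constants. Schweinsberg [Sch] proved the Desai–Fisher formula [DF] under assumptions that force $\log N=o(\log^2(\sigma/\lambda))$, and left faster mutation open. Part (b) gives the speed in that range for Wright–Fisher reproduction.

We do not treat the Moran or diffusion versions of these models.

### 1.3 Method

The starting point is an idea of Champagnat, Méléard, Mirrahimi and Tran [CMMT1]: read population sizes on a logarithmic scale, control the martingale terms, and apply a maximum principle path by path. They derive Hamilton–Jacobi equations for branching populations over bounded rescaled times, with local extinction added in [CMMT2]. Here the individuals compete, and $t\to\infty$ comes before $N\to\infty$.

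The following heuristic explains the proof but is not used in it. The formal equation for the logarithm $U$ of the population density is $\partial_tU=x-m(t)+\psi(-\partial_xU)$ on $\{U>0\}$, where $m$ is the log mean fitness. Following a characteristic from the bulk at time $T$ back to the extinction boundary gives
$$\sup_{y}\int_0^y\big(m(T)-m(T-r)-r\psi'(r)\big)\,dr\approx\log(\text{effective population size}).$$
This equation is monotone in the past values of $m$, so it has a maximum principle. For $m(t)=vt$ its left side is $G(v)$. We prove the maximum principle directly for the particle system, using bounded test functions of the characteristic coordinate.

The transport of cumulants used in Section 3 is classical; see [EPW]. The correlation inequality there is used as in the theory of directed polymers [CY]. Our capped test functions resemble the weights in Hallatschek's tuned models [Hal].

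## 2. Preliminaries

Let $\mu_t$ be the empirical law of the log-fitnesses in generation $t$, with $\mu_0$ deterministic. Let $\mathcal F_t$ be the natural filtration. Write
$$\Lambda_t(y)=\log\mu_t(e^{yx}),\qquad m_t=\Lambda_t(1),\qquad \zeta=\psi(-1),\qquad \tilde m_t=m_t+t\zeta .$$
Let $x_t$ be the largest log-fitness and $Y_t$ the number of individuals that have it. Given $\mathcal F_t$, generation $t+1$ consists of $N$ independent samples from the law $\pi_t$ defined by
$$\pi_t(f)=\int e^{x-m_t}\,\mathbb Ef(x+\xi)\,\mu_t(dx).\tag{1}$$
The letters $c,C$ denote positive absolute constants, which may change from line to line.

**Lemma 3.** There is a constant $V$, independent of $\mu_0$, such that the largest and the smallest log-fitness, divided by $t$, converge to $V$ almost surely and in $L^1$.

*Proof.* In every state, all children pick the same parent with probability at least $N^{1-N}$. When this happens, the population seen from that parent consists of $N$ independent copies of $\xi$. These are regeneration times, and the cycle lengths have geometric tails.

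Let $\xi_{t,i}$ be the mutation increments. Within a cycle, every individual lies within $\sum_t\max_i|\xi_{t,i}|$ of the initial common parent, the sum being over the cycle. This sum is integrable by Wald's identity, so the renewal–reward theorem gives almost sure convergence. The averages $t^{-1}\sum_{r\le t}\max_i|\xi_{r,i}|$ are uniformly integrable, which gives convergence in $L^1$. ∎

Hence $m_t/t$ and $\Lambda_t'(y)/t$ also converge to $V$ in $L^1$.

**Lemma 4.** The process $\tilde m_t$ is a submartingale, so $V\ge-\zeta$. For every bounded stopping time $S$ and every $b>0$,
$$\mathbb P\Big(\sup_{t\ge S}(\tilde m_S-\tilde m_t)\ge b\,\Big|\,\mathcal F_S\Big)\le e^{-Nb}.\tag{2}$$
In particular, this supremum has conditional mean at most $1/N$.

Let $M\ge1$ be an integer and $b\in\mathbb R$. If $\mathbb P(m_M\ge m_0+b)\ge1-p$ from every initial state, then
$$MV\ge b-p\,(b+M\zeta)^+-1/N.\tag{3}$$

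*Proof.* By the arithmetic–geometric mean inequality and (1),
$$\mathbb E[e^{-Nm_{t+1}}\mid\mathcal F_t]\le\pi_t(e^{-x})^N=e^{-N(m_t-\zeta)} .$$
So $e^{-N\tilde m_t}$ is a supermartingale. Jensen's inequality gives the first claim, and the maximal inequality gives (2).

Under the last hypothesis, $\mathbb E(\tilde m_M-\tilde m_0)\ge(1-p)(b+M\zeta)^+-1/N$ from every state. Summing over consecutive blocks of length $M$ gives (3). ∎

Since $e^z\le1+z+z^2$ for $|z|\le1$, we have
$$\mathbb E[e^{A\mu_{t+1}(f)}\mid\mathcal F_t]\le e^{A\pi_t(f+\kappa|f|)}\qquad\text{if } A>0\text{ and }A|f|/N\le\kappa\le1.\tag{4}$$

**Lemma 5.** Let $T\ge n\ge1$ be integers and let $A,\alpha>0$. For $T-n\le t\le T$, take real numbers $L_t$, numbers $\kappa_t\in(0,1]$ and functions $f_t$ with $A|f_t|\le N\kappa_t$. Suppose that $f_{T-n}\le\alpha$ and that, for $t<T$,
$$e^{x-L_t}\,\mathbb E\big[(f_{t+1}+\kappa_{t+1}|f_{t+1}|)(x+\xi)\big]\le f_t(x).$$
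Then, for $D\in(0,\infty]$,
$$\mathbb P\big(0\le m_t-L_t\le D\text{ for }T-n\le t<T,\ \ \mu_T(f_T)\ge2\alpha\big)\le\big(1+n(D\wedge1)\big)e^{-A\alpha}.$$

*Proof.* Put $W_t=e^{A\mu_t(f_t)}$ and $\beta_t=e^{L_t-m_t}$. By (1) and (4), $\mathbb E[W_{t+1}\mid\mathcal F_t]\le W_t^{\beta_t}$. If $0\le m_t-L_t\le D$, then
$$W_t^{\beta_t}\le\beta_tW_t+1-\beta_t\le W_t+(D\wedge1).$$
So the expectation of $W_T$, on the event that this condition holds for all $T-n\le t<T$, is at most $e^{A\alpha}+n(D\wedge1)$. Apply Markov's inequality. ∎

## 3. An upper bound on the speed

**Proposition 6.** For every $N$ and $\xi$,
$$G(V)\le\liminf_{T\to\infty}\frac1T\sum_{t<T}\mathbb E\log\frac N{Y_t}\le\log N .$$

*Proof.* Let $X_1,\dots,X_N$ be independent with law $\pi_t$, and let $y\ge0$. The function
$$\omega(x)=N\,\mathbb E\Big[\Big(e^{yx}+\sum_{i\ge2}e^{yX_i}\Big)^{-1}\Big]$$
is nonincreasing, and $\pi_t(e^{yx}\omega)=1$. Chebyshev's association inequality, under the law proportional to $e^{yx}\pi_t$, gives
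$$\mathbb E\,\frac{\sum_i X_ie^{yX_i}}{\sum_i e^{yX_i}}=\pi_t(xe^{yx}\omega)\le\frac{\pi_t(xe^{yx})}{\pi_t(e^{yx})}.$$
By (1), this says that $\mathbb E[\Lambda'_{t+1}(y)\mid\mathcal F_t]\le\Lambda_t'(y+1)+\psi'(y)$.

Put $d_t(y)=\Lambda_t'(y+1)-\Lambda_t'(y)\ge0$. Summing over $t$ and using Lemma 3,
$$\liminf_{T\to\infty}\frac1T\sum_{t<T}\mathbb E\,d_t(y)\ge(V-\psi'(y))^+ .$$
As $y\to\infty$, we have $\Lambda_t'(y)\to x_t$ and $yx_t-\Lambda_t(y)\to\log(N/Y_t)$. Therefore
$$\log\frac N{Y_t}=\int_0^\infty(x_t-\Lambda_t'(y))\,dy=\int_0^\infty\sum_{j\ge0}d_t(y+j)\,dy\ge\int_0^\infty y\,d_t(y)\,dy .$$
Fatou's lemma finishes the proof. ∎

## 4. A lower bound on the speed

Adding a constant to $\xi$ adds it to $V$ and to $\psi'$, so we may centre $\xi$.

**Proposition 7.** Consider a sequence of models with $\mathbb E\xi=0$. Along it, take numbers $v>0$, integers $\tau\to\infty$ and numbers $\ell\to\infty$ with $\ell\le\log(N/\tau)$. Put $q=\ell/\tau$. Suppose that, for fixed $\delta\in(0,1)$ and $C_0\ge1$:

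- **(H1)** $G(v)\le(1-\delta)\ell$ and $\int_0^\tau y(v-\psi'(y))\,dy\le-\delta\ell$;
- **(H2)** $\tau(v+\zeta)\le C_0q$;
- **(H3)** $\tau\psi''(0)+\sum_{j=0}^\tau\psi''(j)=o(q^2)$ and $\max_{[0,\tau]}\psi''=o\big(q^2(q\wedge1)\big)$.

Then $V\ge v-o(q/\tau)$.

*Proof.* All statements below hold far enough along the sequence. "With high probability" means with probability $1-o(1)$, uniformly in $\mu_0$. Note that $\zeta\ge0$ and $Nq\ge\ell e^\ell\to\infty$. Set
$$n=\tau+1,\quad w=\frac{\delta q}{20},\quad\kappa=\frac1{10n},\quad B=e^{(1-\delta/2)\ell},\quad A=\frac{\kappa N}{2B}\ge ce^{\delta\ell/2}.$$

**Step 1: characteristics.** Let $\mathbb E_y$ denote expectation when the law of $\xi$ is tilted by $e^{y\xi-\psi(y)}$. Under $\mathbb E_y$, the variable $\xi$ has mean $\psi'(y)$ and variance $\psi''(y)$. The function $I(y)=y\psi'(y)-\psi(y)$ is nonnegative and nondecreasing on $[0,\infty)$. Define
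$$\chi_k=\sum_{j<k}(v-\psi'(j)),\qquad F_k=\sum_{j<k}(\chi_{j+1}-I(j)),\qquad h_k(z)=e^{F_k+kz},$$
$$P_kf(z)=e^{\chi_{k+1}+z}\,\mathbb Ef(z+\xi-\psi'(k)).$$
Direct computation gives
$$P_k(h_kf)(z)=h_{k+1}(z)\,\mathbb E_kf(z+\xi-\psi'(k)).\tag{5}$$

Since $\psi'$ is nondecreasing and $\psi'(0)=0$, we have $\sum_{i\le j}\psi'(i)\ge\psi(j)$. Hence $\chi_{j+1}-I(j)\le(j+1)v-j\psi'(j)$, and so
$$F_k\le\int_0^{k-1}y(v-\psi'(y))\,dy+2kv\qquad(k\ge1).$$
By (H2), $nv=O(q)=o(\ell)$. Thus (H1) gives
$$h_k(5w)\le B\quad(0\le k\le n),\qquad h_n(2w)\to0.\tag{6}$$

**Step 2: a bounded supersolution.** Let $\phi(r)=r+\kappa|r|$, an increasing function. Put $r_0(z)=1$ for $z<w$ and $r_0(z)=-1$ for $z\ge w$, and define
$$r_{k+1}=\max\{-B,\ P_k\phi(r_k)\}.$$
We claim that, for $0\le k\le n$,
$$|r_k|\le2h_k\quad\text{on }\mathbb R,\tag{7}$$
$$r_k\le-\tfrac12h_k\quad\text{on }[2w,4w],\tag{8}$$
$$r_k\le-\tfrac12h_k(2w)\quad\text{on }[2w,\infty).\tag{9}$$

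By (5) and induction, $|r_k|\le(1+\kappa)^kh_k$. This gives (7).

For (8), consider a walk started at $z$, with independent centred steps distributed as $\xi-\psi'(j)$ under $\mathbb E_j$, for $j=k-1,\dots,0$. Let $p_k(z)$ be the probability that all its positions, including the first, lie in $[w,5w]$. Then
$$r_k/h_k\le1-2p_k+2\kappa k .$$
Indeed, this holds for $k=0$. In the induction step, (5) and (7) handle the term $P_k\phi(r_k)$. The term $-B$ satisfies the bound because $B\ge h_{k+1}$ wherever $p_{k+1}\ne0$, by (6). Kolmogorov's inequality and (H3) give $p_k\ge0.9$ on $[2w,4w]$. As $2\kappa k\le0.2$, this proves (8).

We prove (9) by induction, the case $k=0$ being clear. By (8), it suffices to bound $r_{k+1}(z)$ for $z>4w$. Put $Z=z+\xi-\psi'(k)$ and $h=h_k(2w)$. If $\mathbb E_0Z\ge3w$, take $y=0$. Otherwise, since $\mathbb E_kZ=z$, we can take $y\in(0,k)$ with $\mathbb E_yZ=3w$. Let
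$$f(z')=e^{-y(z'-2w)}\phi(r_k(z')).$$
By (7)–(9) at level $k$:

- $f\le3h$ on $(-\infty,2w)$, and $f\le0$ on $[2w,\infty)$;
- $f\le-(1-\kappa)h/2$ on $[2w,4w]$, and on all of $[2w,\infty)$ if $y=0$.

With $\varepsilon=w^{-2}\max_{[0,\tau]}\psi''$, Chebyshev's inequality gives $\mathbb E_yf(Z)\le-\frac h2(1-\kappa-7\varepsilon)<0$. Undoing the tilt,
$$\mathbb E\,\phi(r_k(Z))=e^{-I(y)+yw}\,\mathbb E_yf(Z)\le-e^{-I(k)}\,\tfrac h2\,(1-\kappa-7\varepsilon).$$
Since $z>4w$ and $h_{k+1}(2w)=h\,e^{\chi_{k+1}-I(k)+2w}$, we get
$$P_k\phi(r_k)(z)\le-\tfrac12h_{k+1}(2w)\,e^{2w}(1-\kappa-7\varepsilon).$$
Both $\kappa$ and $\varepsilon$ are $o(q\wedge1)$, so $e^{2w}(1-\kappa-7\varepsilon)\ge1$. Also $-B\le-\frac12h_{k+1}(2w)$. This proves (9).

By (7) and (9), $-B\le r_k\le2h_k(2w)$ everywhere. So (6) gives $|r_k|\le2B$ and $r_n\le1/4$.

**Step 3: the maximum principle.** Fix an integer $M\ge3$ and put
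$$L_t=m_0-(3C_0+1)q+vt,\qquad D=(MC_0+1)q,\qquad n'=\Big\lfloor\frac{\delta\tau}{240C_0}\Big\rfloor .$$
For $T\ge n$, let $E_T$ be the event that $0\le m_t-L_t\le D$ for $T-n\le t<T$. We show that, with high probability,
$$E_T\quad\Longrightarrow\quad m_t\ge L_t\ \text{ for }T+n'\le t\le T+2n'.\tag{10}$$

The functions $f_t(x)=r_{T-t}(x-L_t-\chi_{T-t})$ satisfy the hypotheses of Lemma 5 with $\kappa_t=\kappa$ and $\alpha=1/4$. Since $nD=O(\ell)$, with high probability $E_T$ implies
$$\mu_T\big([L_T+w,\infty)\big)\ge1/4.\tag{11}$$

Condition on $\mathcal F_T$ and suppose that (11) holds. Let $\eta_j(x)$ be the probability that a walk from $x$ with steps $\xi$ is at least $L_T+2w/3$ at all times $0,\dots,j$. By (H3) and Kolmogorov's inequality, $\mu_T(\eta_{n'})\ge1/8$. Let $S$ be the first $t\ge T$ with $m_t\ge L_T+w/3$. For $T\le t<S$, (1) gives $\pi_t(\eta_j)\ge e^{w/3}\mu_t(\eta_{j+1})$.

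Since $\tau w\to\infty$, we have $(1-\kappa)e^{w/3}\ge16^{1/n'}$. By (4), the process
$$\exp\big(-16^{-i/n'}A\,\mu_{T+i}(\eta_{n'-i})\big),\qquad0\le i\le n',$$
stopped at $i=S-T$, is therefore a supermartingale. It starts at a value at most $e^{-A/8}$, and is at least $e^{-A/16}$ if it reaches $i=n'$. So $S<T+n'$ with conditional probability at least $1-e^{-A/16}$.

Now apply (2) at time $S\wedge(T+n')$ with $b=w/6$. With high probability, for $S\le t\le T+2n'$,
$$m_t-L_t\ge w/3-w/6-2n'(v+\zeta)\ge0 .$$
This proves (10).

**Step 4: conclusion.** By (2), (H2) and Step 3, the following hold together with high probability:

- $m_t\ge L_t$ for $t\le3\tau$;
- (10) holds for each of the boundedly many times $T=n+jn'\le M\tau$, $j\ge0$;
- if $m_t>L_t+D$ for some $t\le M\tau$, then $m_{M\tau}\ge L_{M\tau}$.

If the premise of the third statement fails, induction on $j$ gives $m_t\ge L_t$ for all $t\le M\tau$. In either case $m_{M\tau}\ge L_{M\tau}$. By (3),
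$$V\ge v-\frac{3C_0+1+o(1)}{M}\cdot\frac q\tau .$$
Since $M$ is arbitrary, the proposition follows. ∎

**Corollary 8.** Let $\xi$, $H$ and $g$ have the form given in Theorem 2(c). Assume only that $\sigma\to0$, $\lambda/\sigma\to\infty$ and $\sigma\lambda^{-1}\log(N\sigma)\to a\in(0,\infty]$. If $H'(0)<v<H'(\infty)$ and $g(v)<a$, then $\liminf V/(\lambda\sigma)\ge v$.

*Proof.* Here $\psi(y)=\lambda H(\sigma y)$, so
$$G(\lambda\sigma v)=(\lambda/\sigma)\,g(v).\tag{12}$$
Choose $a'\in(g(v),a)$, and $y_0>0$ with $\int_0^{y_0}y(v-H'(y))\,dy<0$. Apply Proposition 7 to $\xi-\mathbb E\xi$, with speed $\lambda\sigma(v-H'(0))$, $\ell=a'\lambda/\sigma$ and $\tau=\lceil y_0/\sigma\rceil$.

Eventually $\ell\le\log(N/\tau)$, and (H1) holds for small $\delta$. We have $q\asymp\lambda$, and $\psi''=O(\lambda\sigma^2)$ on $[-1,\tau]$. This gives (H2) and (H3), because $\sigma=o(\lambda\wedge1)$. Finally, $q/\tau=O(\lambda\sigma)$. ∎

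**Proof of Theorem 2.** The inequality $G(V)\le\log N$ is Proposition 6.

(c) The function $g$ vanishes up to $H'(0)$, is continuous and strictly increasing on $[H'(0),H'(\infty))$, and is infinite beyond $H'(\infty)$. So (12) gives the upper bound, and Corollary 8 gives the lower bound.

(a) Here $G(v)=v^3/(6\nu^2)$ for $v\ge0$, which gives the upper bound. For small $\delta$, take
$$v^3=6(1-2\delta)\nu^2\log N,\qquad\tau=\lceil2v/\nu\rceil,\qquad\ell=\log(N/\tau).$$
The integral in (H1) is $-(4+o(1))G(v)$. Also $\tau\asymp v\asymp(\log N)^{1/3}$ and $q\asymp(\log N)^{2/3}$. So Proposition 7 applies and gives $V\ge(1-o(1))v$.

(b) Put $v_0=2\sigma^2u^{-2}\log N$, and note that $\lambda=\sigma e^{-u}\log N$. Then $\mathbb E\xi=o(v_0)$, so we may centre $\xi$. After centring, for $y\ge0$,
$$\lambda\sigma(e^{\sigma y}-1)\le\psi'(y)=O(\lambda\sigma e^{\sigma y}),\qquad\psi''(y)=O(\lambda\sigma^2e^{\sigma y}),\qquad\zeta=O(\lambda\sigma^2).$$
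Thus $\psi'(y)=o(v_0)$ for $\sigma y\le u-3\log u$, and $\psi'(y)/v_0\to\infty$ for $\sigma y\ge u$. Hence $G(bv_0)\sim b\log N$ for each fixed $b>0$, which gives the upper bound.

For the lower bound take
$$v=(1-2\delta)v_0,\qquad\tau=\lceil(u-\log u+2)/\sigma\rceil,\qquad\ell=\log(N/\tau)\sim\log N .$$
Then $v\tau^2/2\le\log N$ eventually, while $\int_0^\tau y\psi'(y)\,dy\ge(e^2-o(1))\log N$. This gives (H1). Next, $q\sim\sigma u^{-1}\log N\asymp\tau v$ and $\zeta=o(v)$, which gives (H2). The two quantities in (H3) are $O(\sigma q)$ and $O(\sigma^2q)$. Since $\sigma=O(1)$ and $\sigma/q\to0$, (H3) holds. So $V\ge(1-o(1))v$. ∎

## 5. The fast ratchet

From now on $\xi=-\sigma J$, $s\le1/2$ and $\theta$ is large. Then
$$s\le\sigma\le\lambda/2,\qquad0\le\zeta=\lambda(e^\sigma-1)\le2\lambda\sigma,\qquad R\le\zeta/\sigma\le2\lambda .$$

To replace $\log N$ by $\log(Ns)$ in Proposition 6, we show that the best class is rarely small. For events $\mathcal A_t$, write $\overline{\mathbb P}(\mathcal A_t)=\limsup_T T^{-1}\sum_{t<T}\mathbb P(\mathcal A_t)$.

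**Lemma 9.** There is an absolute constant $C$ with the following property. Suppose that $\theta\ge C$ and $N\lambda\ge C$. Let $k$ be an integer with $1\le k\le1/\lambda$, and let $k\le K\le N/C$. Then
$$\overline{\mathbb P}(Y_t\le K)\le CkR\,e^{CK/k}+C\sigma k\log(2N/k).$$

*Proof.* Condition on $\mathcal F_t$, suppose that $y=Y_t\le K$, and put $n=y\wedge k$. Let $\hat Y_j$ count the individuals of generation $t+j$ whose log-fitness is $x_t$. Given $\mathcal F_{t+j}$, the variable $\hat Y_{j+1}$ is binomial with parameters $N$ and $p_j=\rho_j\hat Y_j/N$, where
$$\rho_j=e^{x_t-m_{t+j}-\lambda}.$$

*Case 1: $x_t-m_t\le4/n$.* We bound from below the probability that the class dies out.

For $b\ge0$ put $\alpha=1-e^{-1/b}$, with $\alpha=1$ if $b=0$. Then $1/\alpha\ge b+1/2$. So for $p\le1/4$,
$$-\log(1-p\alpha)\le p\alpha(1+\alpha/4)\le\frac p{b+1/4}.\tag{13}$$
Set $b_n=0$ and $b_j=e^{-5/n}(b_{j+1}+1/4)$. Then $b_0\ge e^{-5}n/4$, and $b_j\le n/4$ for all $j$. Let $W_j=e^{-\hat Y_j/b_j}$ for $j<n$, and $W_n=\mathbf 1\{\hat Y_n=0\}$. Stop at the first $j<n$ with $\rho_j>e^{5/n}$ or $p_j>1/4$. By (13), the stopped process is a submartingale.

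Since $n\zeta\le2\sigma\le\lambda$, (2) shows that $\rho_j>e^{5/n}$ for some $j<n$ with probability at most $e^{-N/n}$. If we stop only because $p_j>1/4$, then $W_j\le\exp(-e^{-5}N/n)$. As $1\le y/n\le K/k$ and $N/y\ge C$,
$$\mathbb P(\hat Y_n=0\mid\mathcal F_t)\ge e^{-4e^5y/n}-e^{-N/n}-e^{-e^{-5}N/n}\ge\tfrac12e^{-4e^5K/k}.$$
The time average of $\mathbb E(k^*_{t+k}-k_t^*)$ tends to $kR$. So the event that $Y_t\le K$ and Case 1 holds has $\overline{\mathbb P}$-value at most $2kR\,e^{4e^5K/k}$.

*Case 2: $x_t-m_t>4/n$.* We show that the mean fitness has a good chance of rising.

Let $n_1=\lceil k\log(2N/k)\rceil\ge n\log(2N/n)$. Let $S$ be the first $j$ with $m_{t+j}\ge m_t+\lambda$. For $j<S$ we have $\rho_j\ge e^{2/n}$. Put $u_j=e^{-j/n}/n$. Since $1-e^{-u}\ge ue^{-u}$, the process $e^{-u_j\hat Y_j}$ stopped at $S$ is a supermartingale. We have $u_0y\ge1$ and $Nu_{n_1}\le1/2$. Hence $\mathbb P(S\ge n_1\mid\mathcal F_t)\le e^{-1/2}<2/3$.

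By Lemma 4 and optional stopping at $S\wedge n_1$,
$$\mathbb E[\tilde m_{t+n_1}-\tilde m_t\mid\mathcal F_t]\ge\lambda/3-1/N\ge\lambda/4 .$$
In every state this conditional expectation is nonnegative. The time average of its mean tends to $n_1(V+\zeta)\le2n_1\lambda\sigma$. So Case 2 contributes at most $8n_1\sigma$. ∎

**Proof of Theorem 1(i).** Here $H(y)=e^{-y}-1$ and $\lambda/\sigma\sim\theta$. For $0<v\le1$,
$$g(-v)=\int_0^\infty y\,(e^{-y}-v)^+dy=1-\frac v2\Big[\log^2\frac ev+1\Big].$$
This decreases continuously and strictly from $1$ to $0$ as $v$ goes from $0$ to $1$.

For $a>0$, Corollary 8 gives $\limsup R/\lambda\le v_*(a)$. For $a=0$ the same bound follows from $R\le\zeta/\sigma\sim\lambda$.

For the converse we may assume $a<1$. Put $K=1/(\lambda\theta)$, so that $N/K=Ns\theta^2$. Note that $N\lambda\ge\theta\to\infty$. Lemma 9 gives $\overline{\mathbb P}(Y_t\le k)\le C\lambda k\log(2N/k)$ for integers $1\le k\le K$. Also
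$$\log\frac N{Y_t}\le\log\frac NK+\sum_{1\le k\le K}\frac{\mathbf 1\{Y_t\le k\}}k ,$$
where the sum may be empty. Proposition 6 now yields
$$G(V)\le\log\frac NK+C\lambda K\log\frac{2eN}K=\log(Ns)+O(\log\theta).$$
By (12), $g(-R/\lambda)\le a+o(1)$. Hence $\liminf R/\lambda\ge v_*(a)$. ∎

## 6. The slow ratchet

**Proposition 10.** There are absolute constants $c,C$ such that, if $\lambda\le1$, $\theta\ge C$ and $Ns\ge e^\theta$, then
$$R\le CN\exp\Big(-\frac{c\,Nse^{-\theta}}{\theta^6\log N}\Big).$$

*Proof.* We apply Lemma 5 with a constant level, halfway between the equilibrium values of $m$ for two consecutive best classes. Fix $x_*\in\sigma\mathbb Z$, write $x=x_*-\sigma k$ with $k\in\mathbb Z$, and put $L=x_*-\lambda-\sigma/2$. The operator in Lemma 5 becomes
$$Pf(k)=e^{\lambda+\sigma/2-\sigma k}\,\mathbb Ef(k+J).$$
Write $z=z_j=e^{-\sigma j}$. Induction on $j$, using generating functions, gives
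$$P^jf(k)=z^{k-1/2}e^{\theta(1-z)}\,\mathbb Ef(k+\Pi_j),\qquad\Pi_j\sim\mathrm{Poisson}(\theta(1-z)).\tag{14}$$
Set
$$n=\Big\lceil\frac{4\theta}\sigma\Big\rceil,\quad B=\theta^3e^\theta,\quad\kappa_j=\frac1{(j+1)\theta^2\log N},\quad A=\frac{N\sigma e^{-\theta}}{6\theta^6\log N}.$$
Then $n+1\le5\theta/\sigma\le5N$, so $\sum_{j\le n}\kappa_j\le C\theta^{-2}$. Define an uncapped and a capped sequence by
$$\varphi_0(k)=\frac{1-e^{\lambda+\sigma/4-\sigma k}}\sigma,\qquad\varphi_{j+1}=P(\varphi_j+\kappa_j|\varphi_j|),$$
$$r_0=\max\{-B,\varphi_0\},\qquad r_{j+1}=\max\{-B,\ P(r_j+\kappa_j|r_j|)\}.$$

*The uncapped sequence.* For $k\ge0$ we have $\varphi_0(k)\ge-C\theta$ and $|\varphi_0(k)|\le C(\theta+k)$. By induction,
$$P^j\varphi_0\le\varphi_j\le P^j\varphi_0+\Big(\prod_{i<j}(1+\kappa_i)-1\Big)P^j|\varphi_0| .$$
So (14) gives, for $k\ge0$ and $j\le n$,
$$-C\theta\,z^{k-1/2}e^\theta\le\varphi_j(k)\le C(\theta+k)\,z^{k-1/2}e^\theta,\tag{15}$$
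$$\varphi_j(0)\le z^{-1/2}e^{\theta(1-z)}\Big(\frac{1-e^{\sigma/4+\lambda z}}\sigma+\frac C\theta\Big)<0.\tag{16}$$

*The capped sequence for $k\ge1$.* The value $Pf(k)$ depends only on $f$ on $[k,\infty)$. By (15) the cap is never active for $k\ge1$, so $r_j=\varphi_j$ there.

*The capped sequence at $k=0$.* We have $r_j(0)=\varphi_j(0)$ before the first $j$ with $\varphi_j(0)\le-B$. At that index $r_j(0)=-B$, and (15) forces $\sigma j\ge1$. From then on $\kappa_j\le\sigma/\theta^2$. If $r_j(0)=-B$ for such a $j$, then (15) gives
$$P(r_j+\kappa_j|r_j|)(0)\le e^{\sigma/2}\big(-(1-\kappa_j)B+C\lambda\theta e^\theta\big)\le-Be^{\sigma/2}(1-C\sigma/\theta)\le-B .$$
So $r_j(0)$ stays equal to $-B$. Together with (16), this shows that $r_j(0)<0$ for all $j\le n$.

*The capped sequence for $k<0$.* We use the variation-diminishing property of the Poisson kernel [Kar], and include its proof. Call $f$ *ordered* if $f(k)>0$ implies $f(k')\ge0$ for all $k'>k$. Suppose that $f$ is ordered, $\mathbb Ef(k+J)>0$ and $k'>k$. Let $i_0$ be the least $i\ge k$ with $f(i)>0$. The ratio $\omega(i)=\mathbb P(J=i-k')/\mathbb P(J=i-k)$ is nondecreasing for $i\ge k$. Hence
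$$\mathbb Ef(k'+J)=\mathbb E(\omega f)(k+J)\ge\omega(i_0)\,\mathbb Ef(k+J)\ge0 .$$
So $P$ preserves ordered functions. The other operations in the recursion preserve signs, and $r_0$ is nondecreasing. Thus every $r_j$ is ordered. Since $r_j(0)<0$, we get $-B\le r_j(k)\le0$ for all $k\le0$.

*Applying Lemma 5.* The preceding bounds give $|r_0|\le B+1/\sigma$ and, for $1\le j\le n$,
$$|r_j|\le B+Ce^\theta\sup_{k\ge1}kz^{k/2}\le B+\frac{Ce^\theta}{\sigma j}.$$
Hence $|r_j|\le6\theta B/(\sigma(j+1))$ for $0\le j\le n$. Equivalently, $A|r_j|\le N\kappa_j$. Since $z_n\le e^{-4\theta}$, (15) also gives $r_n\le C\theta e^{-\theta}\le1/10$.

If $m_T<L$, then $\mu_T(r_0)\ge\mu_T(\varphi_0)\ge(1-e^{-\sigma/4})/\sigma\ge1/5$. Lemma 5, with $j=T-t$, $\alpha=1/10$ and $D=\infty$, therefore gives
$$\mathbb P\big(m_t\ge L\text{ for }T-n\le t<T,\ \ m_T<L\big)\le(n+1)e^{-A/10}.\tag{17}$$

Given $\mu_0$, choose $x_*$ so that $m_0-n\zeta-2\sigma<L\le m_0-n\zeta-\sigma$. By (2), $m_t\ge L$ for all $t<n$ except with probability $e^{-N\sigma}\le e^{-A}$. Let $M=\lceil e^{A/20}\rceil$. Summing (17) over $n\le T\le M$ shows that
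$$\mathbb P(m_M<m_0-n\zeta-2\sigma)\le p:=Cne^{-A/20}.$$
Finally, (3) gives $R\le(2n+3)/M+2p\le CNe^{-A/20}$. ∎

**Proof of Theorem 1(ii).** We have $Ns=e^{(a+o(1))\theta}$ and $\log N=e^{o(\theta)}$. So Proposition 10 gives
$$\log(1/R)\ge e^{(a-1+o(1))\theta}.$$

For the converse, fix $\varepsilon\in(0,1)$ and put
$$K=Ne^{-(1-\varepsilon)\theta},\qquad k=\Big\lceil\frac1{\lambda\log^2N}\Big\rceil .$$
Eventually $k\le1/\lambda\le K$, and $K/N\to0$, so Lemma 9 applies. By part (i), $R/\lambda\to0$, and hence $G(V)\sim\theta$. Also
$$\log(N/Y_t)\le(1-\varepsilon)\theta+\mathbf 1\{Y_t\le K\}\log N .$$
So Proposition 6 gives $\overline{\mathbb P}(Y_t\le K)\ge\varepsilon\theta/(2\log N)$ eventually.

The second term in Lemma 9 is $O\big(\sigma\log N+1/(\theta\log N)\big)$. This is $o(\theta/\log N)$. Indeed, $\log N=O(\theta+|\log\sigma|)$, and therefore
$$\frac{\sigma\log^2N}\theta=O\big(\lambda+\sigma\log^2\sigma\big)\to0 .$$
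Hence $CkR\,e^{CK/k}\ge\varepsilon\theta/(4\log N)$, which gives
$$\log(1/R)\le CK\lambda\log^2N+O(\log N)=e^{(a-1+\varepsilon+o(1))\theta}.$$
Since $\varepsilon$ is arbitrary, $\log(1/R)=e^{(a-1+o(1))\theta}$. This is the claim, because $\log(Ns)\sim\log(N\lambda)\sim a\theta$. ∎
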